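\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lah}{\widehat{\lambda}}
\newcommand{\ve}{\varepsilon}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\wt}{\mathrm{wt}}
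\newcommand{\str}{\mathrm{str}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\et}{\widetilde{e}}
\newcommand{\ft}{\widetilde{f}}

\begin{document}
\title{Unipotent representations of real classical groups\\ and one-dimensional sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a cancellation-free formula for the multiplicity of every $K$-type in every special unipotent representation of $O(p,q)$, $Sp(2n,\R)$, $Mp(2n,\R)$, $Sp(p,q)$ and $O^*(2n)$. In good parity the multiplicity is the value at $1$ of a one-dimensional sum. It counts vertices of a generalized Demazure crystal of type $D_N^{(1)}$ or $C_N^{(1)}$ whose string coordinates have prescribed parities. The remaining representations are obtained by tensoring with Kirillov-Reshetikhin crystals. The proof shows that skew Howe duality turns a theta lift into a Demazure operator, and then applies Frobenius splitting in characteristic two.
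\end{abstract}

\section{Introduction}

At $q=1$, Lusztig's $q$-analogue of weight multiplicity counts the $K$-types of a principal series representation of a complex group. Lecouvey and Shimozono \cite{LS} proved that for classical groups, in a stable range, these polynomials are one-dimensional (1-d) sums, that is, graded counts of vertices in affine crystals. Their theorem matches weights by a twist $\la\mapsto\lah$ familiar from Howe duality, whose role they left unexplained. The identity has since been extended to other crystals \cite{LOS} and beyond the stable range \cite{CKL,GILL}.

We show that affine crystals also count the $K$-types of the special unipotent representations of Arthur and Barbasch-Vogan \cite{BV}, which are expected to be building blocks of the unitary dual. For real classical groups these were classified and proved unitary by Barbasch, Ma, Sun and Zhu \cite{BMSZ1,BMSZ2}. They also computed the associated cycles, which govern the $K$-multiplicities asymptotically. The exact multiplicities have been described for theta lifts in the stable range \cite{LM}. When the associated variety has small boundary, they are those of the sections of a vector bundle on a nilpotent orbit \cite{V,DM}. In general they can be computed as alternating sums by the Kazhdan-Lusztig-Vogan algorithm. We know of no earlier formula without signs that covers all these representations.

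Our formula covers the real and quaternionic orthogonal and symplectic groups and the metaplectic groups. We do not treat complex groups or groups of type $A$. The twist appears as the bijection, given by skew Howe duality, between $K$-types and highest weights for a Levi subalgebra of an affine Lie algebra. The two members of a dual pair correspond to two Levi subalgebras with a common part of type $A$; a similar pair of subalgebras is used in \cite[Section 3]{LS}. A theta lift becomes the Demazure operator passing from one to the other. The resulting product of operators involves nondominant weights, so the usual theory of Demazure crystals does not apply to it. It does apply after doubling and a canonical shift, and this produces the parity condition in our formula.

We state everything for the real groups first. The quaternionic groups need only a change of constants, given in section \ref{S:quat}.

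\subsection{Towers of theta lifts}
Let $V$ be a real orthogonal space of signature $(p,q)$ or a real symplectic space of dimension $2n$. Let $G$ be its isometry group, $K=O(p)\times O(q)$ or $U(n)$, and $\gf=\mathfrak{k}\oplus\pf$ the complexified Cartan decomposition.

A \emph{tower} consists of spaces $V_0,V_1,\dotsc,V_\ell=0$, alternately orthogonal and symplectic, and a pair $\eta_j,\eta_j'\in\{0,1\}$ for each orthogonal $V_j$. With $d_j=\dim V_j$, we require that the integers
\[
r_j=\begin{cases} d_{j-1}-d_j+1&\text{if $V_{j-1}$ is symplectic}\\
d_{j-1}-d_j-1&\text{if $V_{j-1}$ is orthogonal}\end{cases}
\]
all have the same parity and satisfy $r_1\ge\dotsm\ge r_\ell\ge0$. If they are even, the symplectic groups are replaced by their metaplectic covers and all their modules are genuine.

The oscillator module $\Y$ of $O(p,q)\times Sp(2n,\R)$ is the space of polynomials on $W=M_{p\times n}(\C)\oplus M_{q\times n}(\C)$. We normalize it so that its graded character at $(k_1,k_2,u)\in O(p)\times O(q)\times U(n)$ is
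\begin{equation}\label{E:fock}
\frac{(\det u)^{(p-q)/2}}{\det(1-t\,k_1\otimes u)\,\det(1-t\,k_2\otimes\overline u)}.
\end{equation}
If $G,G'$ are the two members of this pair in either order, the full theta lift of a $(\gf',K')$-module $\pi'$ is the $(\gf,K)$-module $\Theta(\pi')=(\Y\otimes\pi')_{\gf',K'}$ \cite{H1}. Given a tower, let $\pi_\ell$ be one-dimensional and put
\[
\pi_{j-1}=\Theta(\pi_j)\otimes\chi_{j-1}.
\]
Here $\chi_j$ is the sign character equal to $\det^{\eta_j}\boxtimes\det^{\eta'_j}$ on $K_j$ if $V_j$ is orthogonal, and is trivial otherwise. Every special unipotent representation of good parity has the form $\pi_0$, and the $r_j$ are rows of the nilpotent orbit in its Arthur parameter (section \ref{S:unip}).

\subsection{The affine algebra and the twist}
Fix $N\ge 3\max_j d_j+4$ with $N\equiv r_1+1\pmod 2$. Consider the algebra $D_N^{(1)}$ with nodes $I=\{0,\dotsc,N\}$ and weight lattice $P=\bigoplus_i\Z\La_i$, taken modulo the null root. Weights of level zero are written as vectors in $\mathbb{Q}^N$, so that $\alpha_0=-\epsilon_1-\epsilon_2$, $\alpha_i=\epsilon_i-\epsilon_{i+1}$ for $0<i<N$, and $\alpha_N=\epsilon_{N-1}+\epsilon_N$. Put $x_i=e^{\epsilon_i}$. For $J\subsetneq I$ let $W_J$ be the Weyl group and $D_J$ the Demazure operator of its longest element. Thus $D_J(e^\gamma)$ is the irreducible character of the Levi subalgebra of $J$ when $\gamma$ is $J$-dominant.

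If $V$ is orthogonal, put $g=(N-p+q)/2$ and $J=I\setminus\{g\}$, of type $D_g\times D_{N-g}$. If $V$ is symplectic, put $J=I\setminus\{0,N\}$, of type $A_{N-1}$. In the two cases define
\begin{align*}
S_V(k_1,k_2)&=\prod_{i\le g}x_i^{-p/2}\det(1+x_ik_1)\prod_{i>g}x_i^{q/2}\det(1+x_i^{-1}k_2),\\
S_V(u)&=(\det u)^{-N/2}\prod_{i=1}^N x_i^{-n/2}\det(1+x_iu).
\end{align*}
Skew Howe duality \cite{H2} states that
\begin{equation}\label{E:howe}
S_V=\sum_\la \overline{\ch\,\la}\; D_J(e^{\lah}),
\end{equation}
where $\la$ runs over the following $K$-types and primes denote transposed partitions. In the orthogonal case $\la$ is a pair of partitions $(\mu,\nu)$ labeling representations of $O(p)$ and $O(q)$, with $\mu_1\le g$ and $\nu_1\le N-g$, and
\[
\lah=(\mu'_1-\tfrac p2,\dotsc,\mu'_g-\tfrac p2,\ \tfrac q2-\nu'_{N-g},\dotsc,\tfrac q2-\nu'_1).
\]
In the symplectic case $\la\in(\Z+\frac N2)^n$ is a highest weight with $|\la_i|\le N/2$, and
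\[
\lah=(\tfrac N2-\la_n,\dotsc,\tfrac N2-\la_1)'-(\tfrac n2,\dotsc,\tfrac n2).
\]
For any given $K$-type, $\lah$ is defined once $N$ is large.

\subsection{Demazure crystals and 1-d sums}\label{S:crystal}
Let $B(\nu)$ be the highest weight crystal with highest vertex $b_\nu$. We use Kashiwara's convention for tensor products. For a word $\bi=(i_1,\dotsc,i_m)$ and a set $A$ of vertices, let $\F_\bi A$ be the set of nonzero vertices $\ft_{i_1}^{a_1}\dotsm\ft_{i_m}^{a_m}b$ with $b\in A$ and $a_s\ge0$.

Let $J_0,\dotsc,J_\ell$ be proper subsets of $I$. For $1\le j\le\ell$ let $\nu_j$ be a dominant weight vanishing on the coroots of $J_j$. Choose a reduced word $\bi_j$ for the longest of the minimal coset representatives of $W_{J_{j-1}}/W_{J_{j-1}\cap J_j}$. The generalized Demazure crystal is
\begin{equation}\label{E:B}
\B=\F_{\bi_1}\bigl(b_{\nu_1}\otimes\F_{\bi_2}(b_{\nu_2}\otimes\dotsm\otimes\F_{\bi_\ell}(b_{\nu_\ell})\dotsm)\bigr).
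\end{equation}
By \cite{LLM,J}, this set and all the intermediate ones are stable under the $\et_i$, and the character of $\B$ is $D_{J_0}(e^{\nu_1}D_{J_1}(e^{\nu_2}\dotsm D_{J_{\ell-1}}(e^{\nu_\ell})))$.

The \emph{string} $\str(b)$ of $b\in\B$ is computed as follows. For each letter $i$ of $\bi_1$ in turn, record $\ve_i$ of the current vertex and apply $\et_i$ that many times. This ends at a vertex $b_{\nu_1}\otimes b'$. Continue with $b'$ and $\bi_2$, and so on. The string determines $b$.

Define a vector $\bc$ of the same length. Its entry at the $s$-th letter of the word $\bi_j=(i_1,i_2,\dotsc)$ is the height of the coroot $s_{i_1}\dotsm s_{i_{s-1}}\alpha_{i_s}^\vee$. Put
\[
\B^{\bc}=\{b\in\B\mid \str(b)\equiv\bc\pmod 2\}.
\]

We now attach such data to a tower. For orthogonal $V_j$ of signature $(p_j,q_j)$ put $g_j=(N-p_j+q_j)/2$ and $\Gamma_j=\La_{g_j}$. For symplectic $V_j$ put $\Gamma_j=\La_{e}+\La_{N-e'}$, where $e,e'\in\{0,1\}$ are given by
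\[
e\equiv\sum_{i<j}\eta_i+\sum_{0<i<j}g_i,\qquad e'\equiv\sum_{i<j}\eta'_i+\sum_{0<i<j}(N-g_i)\pmod 2,
\]
the sums being over orthogonal $V_i$. Let $J_j$ be the set of nodes on which $\Gamma_j$ vanishes, and let
\[
\nu_j=(r_j-r_{j+1})\Gamma_j,\qquad\text{where }r_{\ell+1}=1-N.
\]
For a $K_0$-type $\la$ define
\begin{equation}\label{E:F}
F_\la=\bigl\{b\in\B^{\bc}\mid \wt(b)=2\lah+(N-1+r_1)\Gamma_0,\ \ \ve_i(b)\le2\text{ for all }i\in J_0\bigr\}.
\end{equation}
The 1-d sum of the tower is $X_\la(v)=\sum_{b\in F_\la}v^{\deg b}$, where $\deg b$ is the sum of the entries of $\str(b)$ at the letter $0$.

\subsection{$X=U$}
We call our main result the $X=U$ theorem, with $U$ standing for unipotent.

\begin{theorem}[$X=U$]\label{T:main}
For every tower and every $K_0$-type $\la$ for which $\lah$ is defined,
\[
[\pi_0:\la]=X_\la(1)=|F_\la|.
\]
\end{theorem}

Let $B^{N,m}$ and $B^{N-1,m}$ be the Kirillov-Reshetikhin (KR) crystals of the two spin nodes \cite{KMN}. Their characters are those of the $\mathfrak{so}_{2N}$-modules of highest weights $m\omega_N$ and $m\omega_{N-1}$.

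\begin{theorem}\label{T:all}
Let $\pi$ be any special unipotent representation of $O(p,q)$, $Sp(2n,\R)$ or $Mp(2n,\R)$. Following \cite{BMSZ1,BMSZ2}, write $\pi$ as parabolically induced from the module $\pi_0$ of a tower and characters $\psi_1,\dotsc,\psi_f$ of $GL(m_1,\R),\dotsc,GL(m_f,\R)$ or their covers, where $f\ge0$. Let $\delta=\det^{g_0}$ in the orthogonal case and $\delta=\det^{N/2}$ otherwise. Put $B_i=B^{N,m_i}$ if $\psi_i\delta$ is trivial on $O(m_i)$, and $B_i=B^{N-1,m_i}$ if not.

Then, whenever $\lah$ is defined, $[\pi:\la]$ is the number of triples $(\mu,b,b')$ such that $\mu$ is a $K_0$-type, $b\in F_\mu$, $b'\in B_1\otimes\dotsm\otimes B_f$, and
\[
\widehat\mu+\wt(b')=\lah,\qquad \ve_i(b')\le\langle\widehat\mu,\alpha_i^\vee\rangle\quad\text{for all }i\in J_0.
\]
The same holds for $Sp(p,q)$ and $O^*(2n)$ with the changes listed in section \ref{S:quat}.
\end{theorem}

\section{Demazure characters with a half-canonical twist}

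In this section the affine type and the subsets $J_0,\dotsc,J_\ell\subsetneq I$ are arbitrary. Let $\kappa_j$ be the sum of the positive roots of $J_{j-1}$ that are not roots of $J_j$.

\begin{proposition}\label{P:half}
For $1\le j\le\ell$ let $\xi_j\in P$ vanish on $J_{j-1}\cap J_j$. Suppose that
\begin{equation}\label{E:hyp}
2\xi_j+\kappa_j=\nu_j+\zeta_j-\zeta_{j-1},
\end{equation}
where $\nu_j,\zeta_j\in P$ vanish on $J_j$, the $\nu_j$ are dominant, and $\zeta_\ell=0$. Then
\begin{equation}\label{E:half}
D_{J_0}\bigl(e^{\xi_1}D_{J_1}(e^{\xi_2}\dotsm D_{J_{\ell-1}}(e^{\xi_\ell}))\bigr)=\sum_{b\in\B^{\bc}}e^{(\wt(b)-\zeta_0)/2}.
\end{equation}
\end{proposition}

The proof reads strings as leading exponents of sections, as in \cite{Kav,Fu}. It also uses the compatibility of Frobenius splittings with leading terms, for which compare \cite{Kn}.

\begin{proof}
We work over $\overline{\mathbb F}_2$. For Bott-Samelson varieties and Frobenius splitting we refer to \cite{BK}, and to \cite{Ma} in the Kac-Moody case.

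\emph{Step 1: line bundles.} Let $P_J$ be the parahoric subgroups and $Q_j=P_{J_{j-1}\cap J_j}$. The variety
\[
Z=P_{J_0}\times^{Q_1}P_{J_1}\times^{Q_2}\dotsm\times^{Q_{\ell-1}}P_{J_{\ell-1}}/Q_\ell
\]
is smooth and projective. Let $\LL(\xi)$ be the line bundle whose sections are the functions of $(\sg_1,\dotsc,\sg_\ell)$ transforming under each $Q_j$ by $\xi_j$. By Weyl's formula on the fibers, the left side of \eqref{E:half} is the character of the dual of the Euler characteristic of $\LL=\LL(\xi)$.

We have $\omega_Z^{-1}=\LL(\kappa)$. The weight $\zeta_{j-1}$ is a character of $P_{J_{j-1}}$. By \eqref{E:hyp}, multiplication by $\prod_j\zeta_{j-1}(\sg_j)$ is an isomorphism
\[
\LL^2\otimes\omega_Z^{-1}\cong\NN:=\LL(\nu).
\]

Let $(i_1,\dotsc,i_m)$ be the concatenation of the words $\bi_j$, and let $\widetilde Z\to Z$ be the birational morphism from its Bott-Samelson variety. Take $\sg_j(t)$ to be the product of the $\exp(t_sf_{i_s})$ over the letters of $\bi_j$. This gives a chart $\mathbb A^m\subset\widetilde Z$ in which the boundary divisor $Z_s$ is $\{t_s=0\}$. Evaluation at $(\sg_j(t))_j$ identifies sections of our bundles with polynomials in $t$, and the isomorphism above becomes the identity.

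Order monomials lexicographically with $t_1>t_2>\dotsm$. Let $E(\LL)$ and $E(\NN)$ be the sets of leading exponents of nonzero global sections. Monomials are weight vectors, so
\begin{equation}\label{E:lead}
\ch\,H^0(Z,\LL)^*=\sum_{\ba\in E(\LL)}e^{\sum_j\xi_j-\sum_s a_s\alpha_{i_s}}.
\end{equation}

\emph{Step 2: an anticanonical section.} Let $\partial=\sum_sZ_s$ and let $\rho=\sum_{i\in I}\La_i$. Then $\omega_{\widetilde Z}^{-1}=\OO(\partial)\otimes\LL(0,\dotsc,0,\rho)$. The second factor has a section equal to $1$ on the chart, namely the highest matrix coefficient. Hence $\sigma=\bigwedge_s t_s\,\partial/\partial t_s$ is regular on $\widetilde Z$. It is therefore regular on $Z$, since $\widetilde Z\to Z$ is an isomorphism away from codimension two in $Z$.

We claim that as a section of $\LL(\kappa)$ it is the monomial $t^{\bc}$. The Jacobian of $\widetilde Z\to Z$ is block triangular, so we may assume $\ell=1$. Its divisor is supported on $\partial$, and has class $\LL(\kappa_1-\rho)\otimes\OO(-\partial)$. The $Z_s$ form a basis of the Picard group, and $\LL(\gamma)=\OO(\sum_s\langle\gamma,\beta_s^\vee\rangle Z_s)$ with $\beta_s=s_{i_m}\dotsm s_{i_{s+1}}\alpha_{i_s}$. So the exponent of $t_s$ in $\sigma$ is $\langle\kappa_1-\rho,\beta_s^\vee\rangle$. The element $w=s_{i_1}\dotsm s_{i_m}$ sends $\kappa_1-\rho$ to a weight agreeing with $-\rho$ on $J_0$, and sends $\beta_s$ to $-s_{i_1}\dotsm s_{i_{s-1}}\alpha_{i_s}$. The exponent is therefore $c_s$. Since $\sigma$ is invariant under the torus, we also get
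\begin{equation}\label{E:sumc}
\sum_sc_s\alpha_{i_s}=\sum_j\kappa_j.
\end{equation}

Let $\mathrm{Fr}$ be the absolute Frobenius. In characteristic two the Cartier operator is an $\OO$-linear map $\mathrm{Fr}_*\omega^{-1}\to\OO$. It sends $t^\ba\sigma$ to $t^{\ba/2}$ if all entries of $\ba$ are even, and to $0$ otherwise \cite[\S1.3]{BK}.

\emph{Step 3: the bundle $\NN$.} We show that $H^{>0}(Z,\NN)=0$ and $E(\NN)=\str(\B)$.

Cohomology may be computed on $\widetilde Z$, because Bott-Samelson resolutions of flag varieties are rational. By Step 2, $\sigma$ splits $\widetilde Z$ along $\partial$. Hence $\NN$ is a direct summand of $\mathrm{Fr}^e_*(\NN^{2^e}(A))$ whenever $0\le A\le(2^e-1)\partial$. The bundle $\NN$ is globally generated. Moreover $\partial$ supports an ample divisor, as $\widetilde Z$ is a tower of $\mathbb P^1$-bundles with sections $Z_s$. Taking for $A$ a large multiple of this divisor, Fujita's vanishing theorem gives $H^{>0}(\NN)=0$. In particular $\dim H^0(Z,\NN)=|\B|$.

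The $\Z$-form of $V(\nu_1)\otimes\dotsm\otimes V(\nu_\ell)$ has a canonical basis $\{G(b)\}$ indexed by the tensor product crystal \cite{BW}. It has the following properties.
\begin{enumerate}
\item $G(b_{\nu_1}\otimes b')=v_{\nu_1}\otimes G(b')$, where $v_{\nu_1}$ is the highest weight vector.
\item The coefficient of $G(b)$ in $f_i^{(a)}G(b')$ is zero if $a>\ve_i(b)$. If $a=\ve_i(b)$, it is $1$ for $b'=\et_i^{\,a}b$ and zero for other $b'$ \cite[\S5]{Ka}.
\end{enumerate}
For $b\in\B$, the coefficient of $G(b)$ in $\sg_1(v_{\nu_1}\otimes\sg_2(v_{\nu_2}\otimes\dotsm\otimes\sg_\ell v_{\nu_\ell}))$ is a section of $\NN$. Applying (2) at each letter and (1) at the end of each word, we see that its leading term is $t^{\str(b)}$ with coefficient $1$. These $|\B|$ exponents are distinct, so they exhaust $E(\NN)$.

\emph{Step 4: square roots.} Twisting the Cartier operator by $\LL$ gives a map $\tau:\mathrm{Fr}_*\NN\to\LL$. On polynomials it is
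\[
\tau\Bigl(\sum_\ba z_\ba t^\ba\Bigr)=\sum_{\ba\equiv\bc}z_\ba^{1/2}\,t^{(\ba-\bc)/2}.
\]
It has the right inverse $f\mapsto f^2\sigma=f^2t^\bc$. Hence $\LL$ is a summand of $\mathrm{Fr}_*\NN$, and $H^{>0}(Z,\LL)=0$.

The right inverse shows that $2E(\LL)+\bc\subset E(\NN)$. Conversely, if a section of $\NN$ has leading exponent $\ba\equiv\bc$, its image under $\tau$ has leading exponent $(\ba-\bc)/2$. Thus $2E(\LL)+\bc=\str(\B^{\bc})$. Substituting in \eqref{E:lead} and using \eqref{E:sumc} and \eqref{E:hyp} gives \eqref{E:half}.
\end{proof}

\begin{corollary}\label{C:mult}
For $J_0$-dominant $\gamma$, the coefficient of $D_{J_0}(e^\gamma)$ in \eqref{E:half} is the number of $b\in\B^{\bc}$ with $\wt(b)=2\gamma+\zeta_0$ and $\ve_i(b)\le2$ for all $i\in J_0$.
\end{corollary}

\begin{proof}
Replace the sequence of subsets by $J_0,\emptyset,J_0,J_1,\dotsc,J_\ell$, and take the two new weights $\xi$ to be zero. The left side of \eqref{E:half} is unchanged. Let $\varrho=\sum_{i\in J_0}\La_i$, and let $2\rho_0$ be the sum of the positive roots of $J_0$. Then \eqref{E:hyp} holds with the new dominant weights $2\varrho$ and $0$, and with $\zeta_0+2\varrho-2\rho_0$ and $\zeta_0$ as the two new weights $\zeta$.

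The new crystal is the union of the $J_0$-components of the vertices $b_{2\varrho}\otimes b$, where $b\in\B$ and $\ve_i(b)\le2$ for $i\in J_0$. The string of a vertex is its string inside this component, followed by $\str(b)$. So only $b\in\B^{\bc}$ contribute.

For such $b$ write $\wt(b)=2\gamma+\zeta_0$. Then $\gamma\in P$ by \eqref{E:half}, and $\langle\gamma,\alpha_i^\vee\rangle\ge-1$ for $i\in J_0$. By Proposition \ref{P:half} for the sequence $J_0,\emptyset$ with $\xi_1=\gamma$, the component of $b_{2\varrho}\otimes b$ contributes $D_{J_0}(e^\gamma)$. This is zero unless $\gamma$ is $J_0$-dominant.
\end{proof}

\section{Theta lifts and Demazure operators}

Throughout this section $V=V_{j-1}$ and $V'=V_j$ are consecutive spaces of a tower, $\pi'=\pi_j$ and $r=r_j$. The orthogonal one has signature $(p,q)$ and node $g$, and the symplectic one has dimension $2n$.

\subsection{The Euler characteristic}
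Let $\check\OO_j$ be the partition $(r_{j+1},\dotsc,r_\ell)$, with an extra part $1$ if the $r_i$ are odd and $V_\ell$ is symplectic. It labels a nilpotent orbit of the (metaplectic) dual of $G_j$. Half of the neutral element of an associated $\mathfrak{sl}_2$-triple is an infinitesimal character for $G_j$, and we also call it $\check\OO_j$.

We use the following known facts.
\begin{itemize}
\item[(a)] $U(\gf)^{G_\C}$ acts on $\Y$ through a homomorphism to $U(\gf')^{G'_\C}$. This homomorphism takes the infinitesimal character $\check\OO_j$ to $\check\OO_{j-1}$ \cite{P}.
\item[(b)] The maximal ideal with infinitesimal character $\check\OO_{j-1}$ has associated variety $\overline\OO$, where $\OO$ is the Barbasch-Vogan dual of $\check\OO_{j-1}$ \cite{BV,BMSZ0}. Therefore the associated variety of any nonzero module of finite length with this infinitesimal character contains a point whose $G_\C$-orbit has $\OO$ in its closure \cite{V}.
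\end{itemize}
The partition of $\OO$ is obtained from the transpose of $\check\OO_{j-1}$ by adding or removing cells and collapsing. From this recipe, it has at most $r+1$ parts if $V$ is orthogonal and at most $r$ parts if $V$ is symplectic. So the point in (b), as an operator on $V_\C$, has
\begin{equation}\label{E:rank}
\text{rank}\ \ge\ \begin{cases}\dim V'&\text{if $V$ is orthogonal}\\ \dim V'-1&\text{if $V$ is symplectic.}\end{cases}
\end{equation}

The next lemma uses the filtration of \cite{LM}. The Euler characteristic of the oscillator representation was studied in \cite{APS}.

\begin{lemma}\label{L:EP}
Each $\pi_j$ has finite length and infinitesimal character $\check\OO_j$. For a good filtration of $\pi'$, the multiplicity of each $K$-type in $\Theta(\pi')$ is the value at $t=1$ of its multiplicity, a polynomial in $t$, in
\[
\int_{K'}\ch_t\Y\cdot\det(1-t^2\mathrm{Ad}_{\pf'})\cdot\ch_{t^2}(\gr\,\pi').
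\]
\end{lemma}

\begin{proof}
Assume the first statement for $\pi'$. The complex $(\bigwedge^\bullet\pf'\otimes\Y\otimes\pi')_{K'}$ has homology $H_i=H_i(\gf',K';\Y\otimes\pi')$, and $H_0=\Theta(\pi')$. By (a) and Wigner's lemma, every $H_i$ has infinitesimal character $\check\OO_{j-1}$.

Filter the complex by the polynomial degree on $\Y$, plus twice the exterior degree, plus twice the filtration degree on $\pi'$. The associated graded complex is a Koszul complex with homology
\[
T_i=\mathrm{Tor}_i^{S(\pf')}(\gr\,\Y,\gr\,\pi')^{K'}.
\]
Here $S(\pf)$ and $S(\pf')$ act on $\gr\,\Y\cong\C[W]$ through the moment maps $m$ and $m'$. These send $(A,B)\in W$ to $AB^{T}$ on the orthogonal side and to $(A^TA,B^TB)$ on the symplectic side.

By the first fundamental theorem of invariant theory, $S(\pf)$ maps onto $\C[W]^{K'}$. So $T_i$ is a finitely generated $S(\pf)$-module. As operators on $V_\C$ and $V'_\C$, the moment maps have the form $w^*w$ and $ww^*$, so one is nilpotent when the other is. Hence $T_i$ is supported on nilpotent elements and has finite $K$-multiplicities. Since $\gr\,H_i$ is a subquotient of $T_i$, the module $H_i$ has finite length. The spectral sequence gives $\sum_i(-1)^i[H_i:\la]=\sum_i(-1)^i[T_i:\la]$ for each $\la$. It remains to show that $H_i=0$ for $i>0$.

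Suppose that $m(A,B)$ satisfies \eqref{E:rank}. If $V$ is orthogonal, then $2\,\rk(AB^T)\ge2n$. So $A$ and $B$ have rank $n$, and $(A,B)\mapsto(A^TA,B^TB)$ is smooth at this point. If $V$ is symplectic, then $\rk A+\rk B\ge p+q-1$. So $\rk A=p$ or $\rk B=q$, and $(A,B)\mapsto AB^T$ is smooth at this point.

In both cases $m'$ is flat at $(A,B)$, and the higher Tor sheaves vanish there. Thus for $i>0$ no point in the support of $T_i$ satisfies \eqref{E:rank}. The associated variety of $H_i$ lies in this support, so $H_i=0$ by (b).
\end{proof}

\subsection{The Littlewood formulae}
The following identities are the ratio theorems of \cite{CFZ,HPZ}. We give a proof in the range that we need. Write $x_L=x_1\dotsm x_g$ and $x_R=x_{g+1}\dotsm x_N$.

\begin{lemma}\label{L:ratio}
The following hold as formal power series in the variables $y$ and $y'$.
\begin{enumerate}
\item Let $g\ge n+2$, and let $D$ be the Demazure operator of the longest element for $\mathfrak{so}_{2g}$, in the usual variables $z_1,\dotsc,z_g$. For $y=(y_1,\dotsc,y_n)$,
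\[
\int_{O(p)}\prod_iz_i^{p/2}\det(1+z_i^{-1}k)\,\frac{\prod_{a\le b}(1-y_ay_b)}{\prod_a\det(1-y_ak)}\,dk
=D\Bigl(\prod_iz_i^{p/2}\prod_{i,a}(1+y_a/z_i)\Bigr).
\]
\item Let $g>q$ and $N-g>p$, and let $D$ be the corresponding operator for $\mathfrak{gl}_N$. For $y=(y_1,\dotsc,y_p)$ and $y'=(y_1',\dotsc,y'_q)$,
\begin{multline*}
\int_{U(n)}\Bigl(\frac{x_L}{x_R}\Bigr)^{n/2}\prod_{i\le g}\det(1+x_i^{-1}\overline u)\prod_{i>g}\det(1+x_iu)\,
\frac{\prod_{a,b}(1-y_ay'_b)}{\prod_a\det(1-y_au)\prod_b\det(1-y_b'\overline u)}\,du\\
=D\Bigl(\Bigl(\frac{x_L}{x_R}\Bigr)^{n/2}\prod_{i\le g,\,a}(1+y_a/x_i)\prod_{i>g,\,b}(1+x_iy'_b)\Bigr).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S=\prod_iz_i^{p/2}\det(1+z_i^{-1}k)$. Howe duality gives $S=\sum_{\nu_1\le g}[\nu](k)\,\chi_{\widehat\nu}(z)$, where $[\nu]$ is an irreducible character of $O(p)$ and $\widehat\nu=(\frac p2-\nu'_g,\dotsc,\frac p2-\nu'_1)$. The $\widehat\nu$ are exactly the dominant weights in $(\Z+\frac p2)^g$ with first entry at most $p/2$.

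Let $o_\mu$ be the universal orthogonal characters \cite{KT}, evaluated at $k$. Littlewood's Cauchy formula and its transpose read
\[
\frac{\prod_{a\le b}(1-y_ay_b)}{\prod_a\det(1-y_ak)}=\sum_\mu o_\mu\,s_\mu(y),\qquad
S\prod_{i<j}(1-z_i^{-1}z_j^{-1})=\sum_{\mu_1\le g}o_\mu\,f_\mu,
\]
where $f_\mu=(z_1\dotsm z_g)^{p/2}s_{\mu'}(z^{-1})$. By the second formula, for $\mu_1,\nu_1\le g$ the inner product $\langle o_\mu,[\nu]\rangle$ is the coefficient of $f_\mu$ in $\chi_{\widehat\nu}\prod_{i<j}(1-z_i^{-1}z_j^{-1})$. By Weyl's formula this is the coefficient of $\chi_{\widehat\nu}$ in $D(f_\mu)$.

Only partitions $\mu$ with at most $n$ parts occur in the first formula. For these, the highest weight of $f_\mu$ plus $\rho$ has entries $\frac p2-\mu'_i+i-1$, all of absolute value at most $\frac p2+g-1$. So $D(f_\mu)$ is zero or is $\pm\chi_{\widehat\nu}$ for some $\nu$. It follows that $\int o_\mu S=D(f_\mu)$ when $\mu_1\le g$.

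If $\mu_1>g$, run the same argument with $\mu_1$ variables $z_i$. The bound on the entries is then strict. Hence $o_\mu$ is orthogonal to every $[\nu]$ with $\nu_1<\mu_1$, and $\int o_\mu S=0$. Multiplying by $s_\mu(y)$ and summing gives (1), by the dual Cauchy formula.

(2) Use the universal rational characters $s_{[\alpha,\beta]}(u)$ of \cite{Ko}. The fraction in the integrand is $\sum s_{[\alpha,\beta]}s_\alpha(y)s_\beta(y')$. If $S$ is the rest of the integrand, the transposed formula is
\[
S\prod_{i\le g<j}(1-x_j/x_i)=\sum\overline{s_{[\alpha,\beta]}}\,f_{\alpha\beta},\qquad
f_{\alpha\beta}=(x_L/x_R)^{n/2}s_{\alpha'}(x_1^{-1},\dotsc,x_g^{-1})\,s_{\beta'}(x_{g+1},\dotsc,x_N).
\]
The highest weights occurring in $S$ are all the dominant ones in $(\Z+\frac n2)^N$ with entries in $[-\frac n2,\frac n2]$.

Take $\rho=(g-\frac12,\dotsc,g-N+\frac12)$. The $\rho$-shifted highest weight of $f_{\alpha\beta}$ has entries $\frac n2-\alpha'_i+i-\frac12$ and $-(\frac n2-\beta'_i+i-\frac12)$. Since $\alpha'_1\le p$ and $\beta'_1\le q$, they lie in $[-\frac n2-N+g+\frac12,\ \frac n2+g-\frac12]$. The upper bound is strict if $\alpha_1=g$, and the lower bound is strict if $\beta_1=N-g$. The argument of (1) now applies, with the two sets of variables enlarged as needed when $\alpha_1>g$ or $\beta_1>N-g$.
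\end{proof}

\subsection{The recursion}
For an admissible $(\gf,K)$-module $\pi$ define the finite sum
\[
\Phi(\pi)=\int_K\ch\,\pi\cdot S_V=\sum_\la[\pi:\la]\,D_J(e^{\lah}),
\]
with $J$ as in \eqref{E:howe}. Let $\theta$ and $\theta'$ be the diagram automorphisms exchanging $0\leftrightarrow1$ and $N-1\leftrightarrow N$. They invert $x_1$ and $x_N$ respectively. For $k\in O(p)$ we have
\begin{equation}\label{E:flip}
x^{p/2}\det(1+x^{-1}k)=\det k\cdot x^{-p/2}\det(1+xk).
\end{equation}
Hence, for orthogonal $V$, twisting $\pi$ by $\det k_1$ or $\det k_2$ changes $\Phi(\pi)$ by $\theta$ or $\theta'$. Put
\begin{equation}\label{E:gamma}
\gamma=\tfrac12\bigl((n-p)^g,(q-n)^{N-g}\bigr)=(p-n)\La_0+\bigl(n-\tfrac{p+q}2\bigr)\La_g+(q-n)\La_N.
\end{equation}

\begin{proposition}\label{P:theta}
We have
\[
\Phi(\Theta(\pi'))=\begin{cases}
D_J\bigl(e^\gamma\,\Phi(\pi')\bigr)&\text{if $V$ is orthogonal}\\
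D_J\bigl(e^\gamma\,\theta^g\theta'^{\,N-g}\,\Phi(\pi')\bigr)&\text{if $V$ is symplectic.}\end{cases}
\]
\end{proposition}

\begin{proof}
By Lemma \ref{L:EP} we must integrate $S_V\cdot\ch_t\Y\cdot\det(1-t^2\mathrm{Ad}_{\pf'})$ over $K$, and then pair the result with $\gr\,\pi'$. Lemma \ref{L:ratio} will show that the integral is a polynomial in $t$ whose coefficients involve finitely many $K'$-types. So we may put $t=1$ in it and pair with $\ch\,\pi'$.

Let $V$ be orthogonal, so that $\pf'=S^2\C^n\oplus(S^2\C^n)^*$. Apply Lemma \ref{L:ratio}(1) to $O(p)$ with $z=(x_g^{-1},\dotsc,x_1^{-1})$ and $y$ the eigenvalues of $tu$. Apply it to $O(q)$ with $z=(x_{g+1},\dotsc,x_N)$ and $y$ the eigenvalues of $t\overline u$. At $t=1$ we obtain $D_J$ applied to
\[
x_L^{-p/2}x_R^{q/2}(\det u)^{(p-q)/2}\prod_{i\le g}\det(1+x_iu)\prod_{i>g}\det(1+x_i^{-1}\overline u).
\]
Now $\det(1+x^{-1}\overline u)=x^{-n}(\det u)^{-1}\det(1+xu)$, and $N-g=(N+p-q)/2$. So this expression equals $e^\gamma S_{V'}$.

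Let $V$ be symplectic, so that $\pf'=\C^p\otimes\C^q$. The same two identities give
\[
(\det u)^{(p-q)/2}S_V=(x_L/x_R)^{n/2}\prod_{i\le g}\det(1+x_i^{-1}\overline u)\prod_{i>g}\det(1+x_iu).
\]
Apply Lemma \ref{L:ratio}(2) with $y$ and $y'$ the eigenvalues of $tk_1$ and $tk_2$. At $t=1$ we obtain $D_J$ applied to
\[
(x_L/x_R)^{n/2}\prod_{i\le g}\det(1+x_i^{-1}k_1)\prod_{i>g}\det(1+x_ik_2).
\]
By \eqref{E:flip} this equals $e^\gamma(\det k_1)^g(\det k_2)^{N-g}S_{V'}$.
\end{proof}

\begin{example}
Let $\dim V_0=2$, let $V_1$ have signature $(1,1)$ with trivial signs, and let $V_2=0$. Then $r_1=r_2=1$ and $g=N/2$. With $e_i$ denoting elementary symmetric polynomials,
\[
\Phi(\pi_0)=(x_1\dotsm x_N)^{-1/2}\sum_{i,j\ge0}D_J\bigl(e_{g-2i}(x_1,\dotsc,x_g)\,e_{2j}(x_{g+1},\dotsc,x_N)\bigr).
\]
The terms with $i,j>0$ vanish, and the remaining sum is $\sum_{i\in\Z}e_{g-2i}(x_1,\dotsc,x_N)$. So the $K$-types of $\pi_0$ are the even integers, each once, as they must be for the spherical principal series of $SL(2,\R)$.
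\end{example}

\section{Proof of $X=U$}

\subsection{Proof of Theorem \ref{T:main}}
Keep the notation of the previous section. Let $\Gamma$ and $\Gamma'$ be the weights attached to $V$ and $V'$ before any diagram automorphism is applied, namely $\La_g$ for the orthogonal space and $\La_0+\La_N$ for the symplectic one. Let $\kappa$ be the sum of the positive roots of the Levi subalgebra of $V$ that are not roots of that of $V'$. We claim that
\begin{equation}\label{E:key}
2\gamma+\kappa=(N-1+r)(\Gamma'-\Gamma).
\end{equation}
Note that $\La_g-\La_0-\La_N=\frac12(1^g,(-1)^{N-g})$.

If $V$ is orthogonal, then $\kappa=((1-g)^g,(N-g-1)^{N-g})$. The entries of $2\gamma+\kappa$ in the two blocks are then $\mp\frac12(N+p+q-2n-2)$, and $r=p+q-2n-1$. If $V$ is symplectic, then $\kappa=((N-g)^g,(-g)^{N-g})$. The entries are then $\pm\frac12(N+2n-p-q)$, and $r=2n-p-q+1$. This proves \eqref{E:key}.

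Iterate Proposition \ref{P:theta}, starting from $\Phi(\pi_\ell)=1$ and including the twists $\chi_j$. Move all the automorphisms $\theta,\theta'$ to the right. They fix each $\La_{g_j}$, and they carry the weight $\La_0+\La_N$ of a symplectic $V_j$ to the weight $\Gamma_j$ of section \ref{S:crystal}. Let $\gamma_j$ be the resulting image of the weight \eqref{E:gamma} of the $j$-th step, and put
\[
\xi_j=\gamma_j+\tfrac12(d_{j-1}\Gamma_{j-1}-d_j\Gamma_j).
\]
By \eqref{E:gamma}, $\xi_j$ lies in $P$ and vanishes on $J_{j-1}\cap J_j$. Since $D_{J_j}$ commutes with multiplication by powers of $e^{\Gamma_j}$, we obtain
\[
e^{d_0\Gamma_0/2}\,\Phi(\pi_0)=D_{J_0}\bigl(e^{\xi_1}D_{J_1}(e^{\xi_2}\dotsm D_{J_{\ell-1}}(e^{\xi_\ell}))\bigr).
\]

Put $R_j=N-1+r_j$, so that $R_{\ell+1}=0$. Equation \eqref{E:key} gives
\[
2\xi_j+\kappa_j=(R_j-d_j)\Gamma_j-(R_j-d_{j-1})\Gamma_{j-1}.
\]
This is \eqref{E:hyp} with $\nu_j=(r_j-r_{j+1})\Gamma_j$ and $\zeta_j=(R_{j+1}-d_j)\Gamma_j$. The $\nu_j$ are dominant because the $r_j$ decrease, and $\zeta_\ell=0$. Apply Corollary \ref{C:mult} to the weight $\lah+d_0\Gamma_0/2$. It counts vertices of weight $2\lah+R_1\Gamma_0$, and the set being counted is $F_\la$. \qed

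\subsection{Proof of Theorem \ref{T:all}}\label{S:unip}
We use the following results of Barbasch, Ma, Sun and Zhu. An orbit $\check\OO$ has good parity if all its rows are odd (for $Sp(2n,\R)$ and even orthogonal groups) or all are even (for $Mp(2n,\R)$ and odd orthogonal groups).
\begin{itemize}
\item[(U1)] Every special unipotent representation is parabolically induced from characters of general linear groups, or of their covers, and a special unipotent representation of good parity \cite{BMSZ1}, \cite[\S2]{BMSZ2}.
\item[(U2)] Every special unipotent representation of good parity is obtained by a sequence of smooth full theta lifts and sign twists, in which each step adds one row to $\check\OO$. At each step the lift is special unipotent. Its associated cycle over the dual orbit $\OO$ is the geometric theta lift of the previous cycle \cite{BMSZ2}.
\item[(U3)] At each such step the algebraic lift $\Theta(\pi')$ has complex associated variety inside $\overline\OO$. Its associated cycle is bounded above by the same geometric theta lift \cite[\S8]{BMSZ2}; see also \cite{Z}.
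\end{itemize}

The spaces in (U2) form a tower, after adding a last step with $r_\ell=0$ for the group $O(1)$. Other normalizations of the oscillator representation differ from \eqref{E:fock} by sign characters of the orthogonal group and by the sign of one of the two forms. The sign characters are absorbed in the $\chi_j$. The signs of the forms are corrected by changing those of $V_1,V_2,\dotsc$ in turn.

The module $\Theta(\pi')$ maps onto the Harish-Chandra module of the smooth lift. By (U2) and (U3) the kernel has zero associated cycle over $\OO$, so it vanishes by (b). By induction, the Harish-Chandra module of each special unipotent representation of good parity is the module $\pi_0$ of a tower.

Now let $\pi$ be induced as in (U1), and let $V$ be its space. Its restriction to $K$ is induced from $K_0\times\prod_iO(m_i)$, or from the corresponding cover. In the orthogonal case $O(m_i)$ is embedded diagonally, and $V$ and $V_0$ have the same node $g_0$. By \eqref{E:flip}, the restriction of $S_V$ to this subgroup is
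\[
S_{V_0}\cdot\prod_i\Bigl(\delta(k_i)\prod_{a=1}^Nx_a^{m_i/2}\det(1+x_a^{-1}k_i)\Bigr),\qquad k_i\in O(m_i).
\]
By Howe duality for $O(m_i)\times\mathfrak{so}_{2N}$, the integral of the $i$-th factor against $\psi_i$ is $\ch\,B_i$. Frobenius reciprocity gives $\Phi(\pi)=\Phi(\pi_0)\prod_i\ch\,B_i$. A KR crystal restricts to the crystal of a module for the Levi subalgebra of $J_0$. The formula now follows from Theorem \ref{T:main} and the tensor product rule. \qed

\subsection{The quaternionic groups}\label{S:quat}
Here the tower alternates between $Sp(\frac p2,\frac q2)$, with $p,q$ even and $d_j=p+q$, and $O^*(2n)$, with $d_j=2n$. The words orthogonal and symplectic in the definition of $r_j$ refer to the complexified forms. All $r_j$ are odd, and there are no sign characters.

Take $N$ even and use the algebra $C_N^{(1)}$, with $\alpha_0=-2\epsilon_1$ and $\alpha_N=2\epsilon_N$. The formulae for $g$, $S_V$, $\lah$ and \eqref{E:fock} are unchanged, with the compact symplectic groups in place of $O(p)$ and $O(q)$. Put $\Gamma_j=\La_{g_j}$ for $Sp(\frac p2,\frac q2)$ and $\Gamma_j=\frac12(\La_0+\La_N)$ for $O^*(2n)$. Put $r_{\ell+1}=-1-N$, and replace $N-1+r_1$ by $N+1+r_1$ in \eqref{E:F}. In Theorem \ref{T:all} the general linear factors are $GL(m_i,\mathbb H)$, and $B_i=B^{N,m_i}$, whose character is that of the $\mathfrak{sp}_{2N}$-module of highest weight $m_i\omega_N$ \cite{KMN}.

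With these changes both theorems hold, and the proofs change as follows.
\begin{itemize}
\item In Lemma \ref{L:EP}, the maps $A^TA$ and $B^TB$ are formed with alternating forms. The bound \eqref{E:rank} forces $\rk A=\rk B=n$ when $G=Sp(\frac p2,\frac q2)$, because the rank $2\,\rk(AB^T)$ is even. It forces $\rk A=p$ when $G=O^*(2n)$. So $m'$ is again smooth.
\item In Lemma \ref{L:ratio}(1), use $\mathfrak{sp}_{2g}$ and the universal symplectic characters. The products become $\prod_{a<b}$ and $\prod_{i\le j}$, and the shifted entries become $\frac p2-\mu'_i+i$.
\item Proposition \ref{P:theta} holds with the same vector $\gamma$ and without $\theta,\theta'$. Now $\gamma=\frac{p-n}2\La_0+(n-\frac{p+q}2)\La_g+\frac{q-n}2\La_N$, so again $\xi_j\in P$.
\item For $G=Sp(\frac p2,\frac q2)$ we have $\kappa=((-g-1)^g,(N-g+1)^{N-g})$, while $\kappa$ is unchanged for $O^*(2n)$. In both cases $2\gamma+\kappa=(N+1+r)(\Gamma'-\Gamma)$. The numbers $R_j=N+1+r_j$ and $d_j$ are even, so $\nu_j,\zeta_j\in P$.
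\item Statements (U1)--(U3) are proved in \cite{BMSZ1,BMSZ2} for these groups as well.
\end{itemize}

\section{Combinatorial question}
Theorem \ref{T:main} uses only the value $X_\la(1)$. For the principal series of complex groups, the grading of the 1-d sum is that of Lusztig's $q$-analogue. Unipotent representations carry a Hodge filtration \cite{DM}. Is $X_\la(v)$, after a change of normalization, the multiplicity of $\la$ in its associated graded module? It would also be useful to replace $F_\la$ by a set of tableaux that does not involve the auxiliary rank $N$.

\end{document}
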